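\documentclass[12pt]{article}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newcommand{\qed}{\hspace*{\fill}\rule{7pt}{7pt}}
\newcommand{\X}{\mathcal X}

\title{High degree regular graphs decompose into large trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the edges of any $d$-regular graph can be partitioned into
copies of any given tree with $m$ edges, provided that $2m$ divides $d$
and $d\ge Cm\log^{14}(m+1)$. This proves the conjecture of Graham and
H\"aggkvist up to a polylogarithmic factor in the degree. We also answer a
question of Alon and Wormald on partitions into spanning forests with
large components.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and have no loops or multiple edges. For a
tree $T$, a {\em $T$-decomposition} of a graph is a partition of its edges
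into copies of $T$. A {\em star factor} is a spanning forest whose
components are stars. Alon and Wormald \cite{AW} proved that large minimum
degree forces a star factor with large stars, and ended their paper by
asking whether it also allows all the edges to be partitioned into spanning
forests with large components. There are two natural demands that one can
make of a partition into large trees. One can ask that the trees form
spanning forests, or one can prescribe their shape.

The second demand is the subject of a conjecture of Graham and H\"aggkvist
\cite{Ha}: if $T$ is a tree with $m$ edges, then every $2m$-regular graph
has a $T$-decomposition. By Petersen's $2$-factor theorem, the same would
then hold whenever the degree is a multiple of $2m$. Our main result
establishes this for all multiples from $m\log^{O(1)}m$ on, with no
assumption on the tree and no further assumption on the graph.

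\begin{theo}
\label{t11}
There is an absolute constant $C$ for which the following holds. If $T$ is
a tree with $m\ge1$ edges, $2m$ divides $d$, and
$d\ge Cm\log^{14}(m+1)$, then every $d$-regular graph has a
$T$-decomposition.
\end{theo}

The conjecture is known when the girth of the graph exceeds the diameter of
the tree \cite{Ha}. For complete graphs it is Ringel's conjecture, proved
for large $m$ by Montgomery, Pokrovskiy and Sudakov \cite{MPS} and by
Keevash and Staden \cite{KS}. For arbitrary regular graphs, Montgomery,
M\"uyesser, Pokrovskiy and Sudakov \cite{MMPS} found decompositions of
almost all the edges into long paths. The closest exact results for general
trees come from the work on the Bar\'at--Thomassen conjecture. Bensmail,
Harutyunyan, Le, Merker and Thomass\'e \cite{BHLMT} proved that every
sufficiently edge-connected graph whose size is divisible by $m$ has a
$T$-decomposition, and Hasanvand \cite{Has} showed that edge-connectivity
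$O(m)$ and minimum degree $2^{O(m)}$ suffice. These two theorems do not
assume regularity, but they only reach trees whose size is at most
logarithmic in the degree. As far as we know, no subexponential bound on
$d$ was previously available in Theorem \ref{t11}.

We turn to the first demand. In the generality in which it was asked in
\cite{AW}, and again for star factors by Nenadov \cite{Ne}, the question has
a negative answer. The disjoint union of $K_{d+1}$ and $K_{2d+2}$ has at
most $d$ edge-disjoint spanning forests without isolated vertices, while
$d+1$ forests are needed to cover its edges. For regular graphs the answer
is positive. We prove this first, since the argument is a simple model for
one step of the main proof.

\begin{theo}
\label{t12}
There is an absolute constant $c>0$ such that, for all large $d$, the edges
of every $d$-regular graph can be partitioned into star factors in which
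each star has at least $cd/\log d$ edges.
\end{theo}

By \cite[Theorem 1.2]{AW}, the order $d/\log d$ cannot be improved even if
only one star factor is required.

We have not tried to optimize the constants or the exponent $14$.
Logarithms are natural unless a base is shown, and all constants implicit in
$O(\cdot)$ are absolute. A digraph is {\em $r$-regular} if all its indegrees
and outdegrees equal $r$. A graph is {\em $(s,\alpha)$-sparse} if every set
$U$ of at most $s$ vertices spans at most $\alpha|U|$ edges. It is enough to
check this for connected sets $U$. For the Local Lemma and the inequalities
of Chernoff and Hoeffding we refer to \cite{AS}.

Section 2 contains the proof of Theorem \ref{t12}, Section 3 that of
Theorem \ref{t11}, and Section 4 some remarks and open problems.

\section{Star factors}

The use of random lists and Hall's theorem below follows the work of Alon,
McDiarmid and Reed \cite{AMR} on star arboricity. We add a round of random
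requests, which makes all the stars large.

\medskip
\noindent{\bf Proof of Theorem \ref{t12}:}\,
Orient the graph so that every indegree and outdegree is
$\lfloor d/2\rfloor$ or $\lceil d/2\rceil$. Put $s=\lceil100\log d\rceil$
and take $q=\lceil d/2\rceil+s$ colors. Each vertex $v$ will get a list
$L(v)$ of $q-d^+(v)\in\{s,s+1\}$ colors. We look for a coloring of the arcs
in which the arcs leaving each vertex $u$ receive the colors outside $L(u)$,
once each, and every arc entering $v$ receives a color from $L(v)$. In such
a coloring, the arcs of color $\gamma$ form a star factor whose centers are
the vertices with $\gamma$ in their lists.

Choose the lists uniformly and independently, each in a random order. Each
arc $uv$ independently decides, with probability $1/4$, to {\em request} the
color in a uniformly random position of $L(v)$. The request is {\em granted}
if this color is not in $L(u)$ and no other arc leaving $u$ requests it.

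Let $A_u$ be the event that the granted requests on the arcs leaving $u$
cannot be extended to a coloring of these arcs as above. Condition on $L(u)$
and on the colors requested by these arcs. Except with probability
$e^{-\Omega(d)}$ there are at most $d/6$ requests, so that $r\ge d/4$ arcs
remain to be matched with $r$ colors. The lists of their heads are
independent, and each is uniform subject to containing at most one specified
color. Hence each misses a given set of $j$ colors with probability at most
$(1-j/q)^{s-1}$. If Hall's condition fails, then for some $i,j\ge1$ with
$i+j=r+1$ there are $i$ arcs whose lists all miss the same $j$ colors. Here
$\max(i,j)\ge q/5$, and there are at most $2d^{2a}$ choices of the arcs and
colors with $\min(i,j)=a$. Thus
$$
\Pr(A_u)\le e^{-\Omega(d)}+\sum_{a\ge1}2d^{2a}e^{-a(s-1)/5}<d^{-10}.
$$

Let $B_v$ be the event that for some $\gamma\in L(v)$ fewer than $d/(100s)$
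requests for $\gamma$ are granted on arcs entering $v$. Fix a color
$\gamma$. The expected number of in-neighbors, or of out-neighbors, of a
vertex that have $\gamma$ in their lists is at most $s+1$. So with
probability at least $1-d^{-20}$ none of these numbers exceeds $3s$, at $v$
or at any neighbor of $v$. Condition on such lists, with $\gamma\in L(v)$.
At least $d/3$ in-neighbors $u$ of $v$ have $\gamma\notin L(u)$. For each of
them, independently, a request for $\gamma$ is made and granted on $uv$ with
probability at least
$\frac1{4(s+1)}\left(1-\frac{3s}{4s}\right)\ge\frac1{17s}$. Chernoff's
inequality and a union bound over $\gamma$ give $\Pr(B_v)<d^{-10}$.

The event $A_v\cup B_v$ depends only on choices made within distance $2$ of
$v$, so it is mutually independent of all but at most $d^5$ of the other
such events. By the Local Lemma they can all be avoided. The resulting
coloring has at least $d/(100s)$ edges in every star. \qed

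\section{The proof of the main result}

We grow all the copies of $T$ at the same time, one edge of $T$ in each
step. After the graph is oriented, a step consists of choosing a regular
subdigraph among the unused arcs and, at each vertex, matching the partial
copies that wait there with the chosen arcs leaving it. If the copies were
allowed to meet themselves, nothing more would be needed. This is the usual
starting point, see \cite{Ha,BHLMT}. To keep them injective we need two
conditions: no copy is barred from many of the arcs, and no arc is barred
for many of the copies. The difficulty is that errors must not accumulate
over the $m$ steps, and that in the last steps there is almost no choice of
arcs.

For the first condition we obtain the subdigraphs by repeated halving, and
postpone each halving until it is needed. A part that will serve for $r$
steps then waits only about $r$ steps, during which the copies gain few
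vertices. For the second condition we keep all the parts sparse on small
sets. The copies that are barred from a given vertex are then dispersed
faster than they can gather. Finally, a copy that waits at a vertex while
another of its branches is being built reserves all the out-neighbors of
that vertex, so that the wait does it no harm.

Throughout this section $\ell$ is a sufficiently large integer,
$M=2^{2\ell}$ and $Q=M^{10}$. We use the following form of the Local Lemma.

\begin{lemma}
\label{l31}
Consider finitely many events determined by independent random variables,
each event having a positive integer {\em order}. Suppose that an event of
order $t$ involves at most $Qt$ variables and has probability at most
$Q^{-4t}$, and that for every $t$ each variable is involved in at most $Q^t$
events of order $t$. Then with positive probability none of the events
occurs.
\end{lemma}
{\bf Proof:}\,
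Give an event of order $t$ the weight $Q^{-3t}$. The events that share a
variable with it have total weight at most
$Qt\sum_{j\ge1}Q^{-2j}\le2t/Q$. The product of $1-x$ over their weights $x$
is therefore at least $e^{-4t/Q}\ge Q^{-t}$, and the general Local Lemma
\cite[Lemma 5.1.1]{AS} applies. \qed

\medskip
As in the work of Bilu and Linial \cite{BL}, some of our events are indexed
by connected sets. Recall that in a graph of maximum degree $\Delta$ a
vertex lies in at most $(e\Delta)^t$ connected sets of size $t$. We also use
Chernoff's inequality in the following form. If $Z$ is a sum of independent
variables with values in $[0,b]$ and ${\rm E}Z\le\mu$, then for
$0<\delta\le1$ and $x>0$,
\begin{equation}
\label{e31}
\Pr\big(Z>(1+\delta)\mu+2bx/\delta\big)\le e^{-x}.
\end{equation}

A {\em load} at a vertex $v$ of a graph is an assignment $\omega$ of weights
$\omega_e\in[0,1]$ to the edges at $v$. For a subgraph $F$, we write
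$\omega(F)$ for the total weight of its edges at $v$. The next two lemmas
show that a regular bipartite graph can be halved exactly while many loads
are halved approximately, with errors that do not depend on the number of
vertices. The first uses the method of Beck and Fiala \cite{BF}, with a
separate potential at each vertex, of the kind used by Levy, Ramadas and
Rothvoss \cite{LRR}.

\begin{lemma}
\label{l32}
Let $R$ be a bipartite graph with all degrees even, with at most $M^5$ loads
at each vertex. Then there are signs $z_e\in\{-1,1\}$, $e\in E(R)$, which
sum to zero at every vertex and satisfy
$|\sum_e\omega_ez_e|\le\omega(R)/\ell+O(\ell^2)$ for every load $\omega$.
\end{lemma}
{\bf Proof:}\,
Add the all-one load at each vertex, and put $\lambda=1/(10\ell)$. For a
vertex $v$ let $\Phi_v(z)=\sum_\phi e^{\phi(z)}$, where $\phi$ runs over the
functions
$$
\phi(z)=\pm\lambda\sum_e\omega_ez_e-10\lambda^2\sum_e\omega_e^2z_e^2
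$$
given by the loads $\omega$ at $v$ and the two signs. Call
$z\in[-1,1]^{E(R)}$ {\em good} if it sums to zero at every vertex, and at
each vertex $v$ one of the following holds:

\smallskip\noindent
(a) $\Phi_v(z)\le\Phi_v(0)$;

\noindent
(b) there is $z'\in[-1,1]^{E(R)}$ with $\Phi_v(z')\le\Phi_v(0)$ such that
$z_e=z'_e\in\{-1,1\}$ for all but at most $8$ edges $e$ at $v$.

\smallskip\noindent
The good vectors form a compact set containing $0$. Choose a good $z$ with
$\sum z_e^2$ as large as possible, and call $e$ {\em free} if $|z_e|<1$.
Suppose that there are free edges, and let $a_v$ be their number at $v$.
Since the degrees are even and the sums are zero, $a_v\ne1$.

Consider a vertex $v$ with $a_v\ge9$. It satisfies (a). The second
derivative of $\Phi_v$ at $z$ in a direction $y$ is
$$
\sum_\phi e^{\phi(z)}\langle\nabla\phi(z),y\rangle^2-20\sum_{e\ni v}\beta_ey_e^2,
\qquad\mbox{where}\quad
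\beta_e=\lambda^2\sum_\phi e^{\phi(z)}\omega_e^2>0 .
$$
Restrict $y$ to the free edges. Since
$|\partial\phi/\partial z_e|\le2\lambda\omega_e$, the first sum is a
positive semidefinite form of trace at most $4a_v$ in the coordinates
$\sqrt{\beta_e}\,y_e$. At most $a_v/4$ of its eigenvalues exceed $16$. Hence
there are at most $1+a_v/4$ homogeneous linear conditions on $y$ which
ensure that the first derivative vanishes and the second is at most
$-4\sum_{e\ni v}\beta_ey_e^2$. Under these conditions
$\Phi_v(z\pm\varepsilon y)\le\Phi_v(z)$ for small $\varepsilon$.

Impose these conditions at every vertex with $a_v\ge9$, and require $y$ to
sum to zero at every vertex with $a_v\ge2$. Each vertex contributes at most
$a_v/2$ conditions, so there are no more conditions than free edges. The
conditions on the sums are linearly dependent, because $R$ is bipartite.
Thus there is a solution $y\ne0$ supported on the free edges. A vertex with
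$a_v\le8$ satisfies (b), and continues to do so when free coordinates are
changed. So both $z+\varepsilon y$ and $z-\varepsilon y$ are good for small
$\varepsilon$, contradicting the choice of $z$.

It follows that $z$ is a vector of signs. At each vertex $v$ it differs in
at most $8$ coordinates from some $z'$ with $\Phi_v(z')\le2(M^5+1)$. For a
load at $v$ this gives
$\lambda|\sum\omega_ez'_e|\le10\lambda^2\omega(R)+O(\ell)$, and the lemma
follows. \qed

\medskip
To preserve sparsity as well we alternate at random along short cycles, a
device used for degree-preserving sparsification in \cite{CGPSSW}.

\begin{lemma}
\label{l33}
Let $2\le r\le M$ and $s\le M$. Let $H$ be an $r$-regular $(s,\alpha)$-sparse
bipartite graph with at most $M^5$ loads at each vertex. Then $H$ is the
edge-disjoint union of spanning regular subgraphs $H_1,H_2$ of degrees
$\lfloor r/2\rfloor$ and $\lceil r/2\rceil$, such that each $H_i$ is
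$\big(s,(\frac12+\frac1\ell)\alpha+O(\ell^3)\big)$-sparse and
$$
\omega(H_i)\le\Big(\frac12+\frac1\ell\Big)\omega(H)+O(\ell^2)
\quad\mbox{for every load }\omega .
$$
\end{lemma}
{\bf Proof:}\,
If $r$ is odd, move a perfect matching into $H_2$. This affects only the
error terms, so we may assume that $r$ is even. Take a maximal family of
edge-disjoint cycles of length at most $5\ell$, and let $R$ consist of the
remaining edges. All degrees in $R$ are even. A graph of minimum degree at
least $3$ and girth greater than $5\ell$ has more than $M$ vertices, so $R$
is $(s,2)$-sparse. Divide $R$ between $H_1$ and $H_2$ according to the signs
given by Lemma \ref{l32}.

Divide the edges of each cycle of the family alternately between $H_1$ and
$H_2$, choosing one of the two ways at random, independently for different
cycles. The degrees are now as required. Let $U$ be a connected set of size
$t\le s$ in $H$. The number of edges that the cycles give to $H_i$ inside
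$U$ is a sum of independent variables in $[0,5\ell]$ with mean at most
$\alpha t/2$. By (\ref{e31}) with $\delta=2/\ell$, it exceeds
$(\frac12+\frac1\ell)\alpha t+500\ell^3t$ with probability at most
$e^{-100\ell t}\le Q^{-4t}$. Give this event order $t$. Similarly, if the
cycles have total weight $w$ under some load, then the weight they give to
$H_i$ exceeds $(\frac12+\frac1\ell)w+100\ell^2$ with probability at most
$Q^{-4}$. Give this event order $1$.

An event of order $t$ involves at most $Mt$ cycles, and a cycle is involved
in at most $10\ell((eM)^t+M^5)\le Q^t$ events of order $t$. By Lemma
\ref{l31} all the events can be avoided. Adding the contribution of $R$
completes the proof. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t11}:}\,
Let $\ell$ be the larger of $\lceil\log_2(m+1)\rceil$ and a large absolute
constant. If $C$ is large enough, then $d/(2m)\ge4\ell^{14}$. We can then
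write $d/(2m)=\ell^5x+(\ell^5+1)y$ with integers $x,y\ge\ell^9$, and break
$x$ and $y$ into summands between $\ell^9$ and $2\ell^9$. By Petersen's
theorem it thus suffices to decompose a $2NK$-regular graph $G$, where
$$
N\in\{\ell^5,\ell^5+1\},\qquad \ell^9\le k\le2\ell^9,\qquad K=km .
$$
Put
$$
\theta=\frac1{1000\ell^2},\qquad s=\frac{4\ell NK}{\theta}=4000\ell^3NK .
$$
Since $m<2^\ell$, both $s$ and $N^2K$ are at most $M$.

Orient $G$ along Euler tours. Replace each vertex by $N$ {\em clones}, and
give each clone $K$ of the arcs leaving the vertex and $K$ of the arcs
entering it. This yields a $K$-regular digraph $D$ whose arcs correspond to
the edges of $G$. For a clone $u$, let $\pi(u)$ be the vertex it came from,
and let $\Gamma(u)$ be the image under $\pi$ of its out-neighborhood in $D$.
As $G$ is simple, $\Gamma(u)$ has $K$ elements and does not contain
$\pi(u)$. Let $H$ be the bipartite graph that has two vertices $u^+,u^-$ for
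each clone $u$ and an edge $u^+v^-$ for each arc $uv$. We identify subgraphs
of $H$ with subdigraphs of $D$.

\begin{claim}
\label{c34}
The arcs can be distributed among the clones so that the following hold.

\noindent
(i) $|\Gamma(u)\cap\Gamma(u')|\le6K/N$ for any two distinct clones $u,u'$.

\noindent
(ii) For each clone $v$ and each vertex $w\ne\pi(v)$ of $G$, at most $6K/N$
in-neighbors $u$ of $v$ satisfy $w\in\Gamma(u)$.

\noindent
(iii) $H$ is $(s,O(K/\ell^2))$-sparse.
\end{claim}
{\bf Proof:}\,
At each vertex distribute the outgoing arcs uniformly at random, and do the
same for the incoming arcs, all these choices being independent. Each
quantity to be bounded counts how many of certain events $E_i$ occur. Since
we are sampling without replacement, there are numbers $p_i$, given below,
such that any collection of the $E_i$ occurs with probability at most the
product of the corresponding $p_i$. If $\sum p_i\le\mu$ and
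$j=\lceil6\mu\rceil$, then at least $j$ of them occur with probability at
most $\mu^j/j!\le2^{-6\mu}$.

In (i) we may assume that $\pi(u)\ne\pi(u')$, as otherwise the sets are
disjoint. There is one event for each common out-neighbor of $\pi(u)$ and
$\pi(u')$. In (ii) there is one event for each common in-neighbor $x$ of
$\pi(v)$ and $w$, namely that the arc from $x$ to $\pi(v)$ is given to $v$,
and the arcs from $x$ to $\pi(v)$ and to $w$ leave the same clone. In both
cases there are at most $NK$ events with $p_i=N^{-2}$, so we can take
$\mu=K/N\ge\ell^4/2$. Give the failures of (i) and (ii) order $1$.

For (iii), let $U$ be a set of $t\le s$ vertices of $H$. Let $p_x^+$ and
$p_x^-$ be the fractions of the clones $u$ of $x$ with $u^+\in U$ and with
$u^-\in U$, respectively. An arc $xy$ of $G$ becomes an edge inside $U$ with
probability $p_x^+p_y^-$. These numbers sum to at most
$(t/N)^2\le4000Kt/\ell^2$, which we take as $\mu$. Give order $t$ to the
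event that $U$ spans more than $6\mu$ edges. We need this event only when
$U$ is connected in the graph that joins $u^+$ to $v^-$ whenever
$\pi(u)\pi(v)$ is an arc of $G$. That graph has maximum degree
$N^2K\le M$.

An event of order $t$ has probability at most $Q^{-4t}$ and involves at most
$Mt$ of the choices. Each choice is involved in at most
$M^4+N(eM)^t\le Q^t$ events of order $t$. The claim follows from Lemma
\ref{l31}. \qed

\medskip
Fix such a digraph $D$. Root $T$, and order the children of each vertex so
that the last child has the largest subtree, as in the heavy path
decomposition of \cite{ST}. Number the vertices $0,1,\ldots,m$ in the
corresponding depth-first order, and let $p(i)<i$ be the parent of $i$. Let
$P(i)$ be the set of those ancestors $a$ of $i$ for which $i$ lies in the
subtree of a child of $a$ other than the last one. Passing to such a child
at least halves the subtree. Hence
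\begin{equation}
\label{e32}
|P(i)|\le\ell\qquad\mbox{and}\qquad P(i)\subseteq P(p(i))\cup\{p(i)\}.
\end{equation}

We construct a family $\X$ of {\em copies}. After step $j$, a copy is a map
$X$ from $\{0,\ldots,j\}$ to the clones. At the start there are $k$ copies
with $X(0)=u$ for each clone $u$. Define
$$
B_i(X)=\{\pi(X(i')):i'<i\}\ \cup\bigcup_{a\in P(i)}\Gamma(X(a)).
$$
This is the set of vertices of $G$ barred to the children of $i$. Note that
it depends only on $X(0),\ldots,X(i-1)$. For a clone $u$ and a vertex
$w\ne\pi(u)$ of $G$, let $g_i(u,w)$ be the number of copies with $X(i)=u$
and $w\in B_i(X)$. Put $g_i(u,\pi(u))=0$, and let
$$
U_t(i,w)=\{u: g_i(u,w)>t\theta k\}.
$$
After step $j$ the following will hold.

\begin{itemize}
\item[\bf (A)] There are arc-disjoint spanning $k$-regular subdigraphs
$D_1,\ldots,D_j$ of $D$ such that, for $1\le i\le j$, the map
$X\mapsto X(p(i))X(i)$ is a bijection from $\X$ to the arcs of $D_i$.
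\item[\bf (B)] $\pi(X(i))\notin B_{p(i)}(X)$ for all $X\in\X$ and
$1\le i\le j$.
\item[\bf (C)] $|U_t(i,w)|\le s2^{-t}$ for all $0\le i\le j$, all $w$, and
$1\le t\le3\ell$.
\end{itemize}

These hold for $j=0$, as $B_0(X)$ is empty. By (A), for each $i\le j$ every
clone equals $X(i)$ for exactly $k$ copies.

\begin{claim}
\label{c35}
If (A) and (B) hold, then $\pi\circ X$ is injective for every copy $X$.
\end{claim}
{\bf Proof:}\,
Let $i'<i\le j$ and $a=p(i)$, so that $\pi(X(i))\in\Gamma(X(a))$. If $i'<a$,
then $\pi(X(i'))\ne\pi(X(i))$ by (B). If $i'=a$, use
$\pi(X(a))\notin\Gamma(X(a))$. If $i'$ is a child of $a$, then $X(i')$ and
$X(i)$ are the heads of different arcs leaving $X(a)$, so their images under
$\pi$ differ. In the remaining case $p(i')$ lies in the subtree of a child
of $a$ that precedes $i$. Then $a\in P(p(i'))$, and (B) gives
$\pi(X(i'))\notin\Gamma(X(a))$. \qed

\medskip
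After step $m$ the digraphs $D_i$ exhaust $D$, and the maps $\pi\circ X$
give a $T$-decomposition of $G$. It remains to carry out the steps.

We first describe how $D_j$ is chosen. We follow four kinds of loads on $H$,
two of which change as the copies grow.

\begin{itemize}
\item[\bf (L1)] At $u^+$, for each copy $X$: the arc $uv$ has weight $1$ if
$\pi(v)$ is in the current image of $\pi\circ X$, and $0$ otherwise.
\item[\bf (L2)] At $u^+$, for each clone $u'\ne u$: the arc $uv$ has weight
$1$ if $\pi(v)\in\Gamma(u')$, and $0$ otherwise.
\item[\bf (L3)] At $v^-$, for each $w\ne\pi(v)$: the arc $uv$ has weight $1$
if $w\in\Gamma(u)$, and $0$ otherwise.
\item[\bf (L4)] At $v^-$, for each vertex $a$ of $T$ and each vertex $w$ of
$G$: the weight of $uv$ is $1/k$ times the number of copies with $X(a)=u$
and $\pi(X(i))=w$ for some $i\ge a$ embedded so far. It is $0$ until $a$ is
embedded.
\end{itemize}

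Initially every load has total weight at most $6K/N$, by Claim \ref{c34}.
Weights never decrease, and in one step the total weight of a load grows by
at most $N$. Indeed, for (L1) it grows by at most $1$, and for (L4) we use
the fact that exactly $Nk$ copies arrive at clones of $w$ in each step. At
any time the numbers of nonzero loads of the four kinds at a vertex of $H$
are at most $(m+1)NKk$, $NK^2$, $K^2$ and $(m+1)^2Kk$, respectively. Their
sum is less than $M^5$.

Form a binary tree of intervals with root $\{1,\ldots,K\}$, in which the
children of an interval $I$ with $|I|\ge2$ consist of its first
$\lfloor|I|/2\rfloor$ and its last $\lceil|I|/2\rceil$ elements. Its depth
is at most $2\ell$. Put $J_j=\{(j-1)k+1,\ldots,jk\}$, and let $\tau(I)$ be
the index $j$ for which $\min I\in J_j$. Each interval $I$ will get a
spanning $|I|$-regular subgraph $H_I$ of $H$, and the root gets $H$ itself.
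At the beginning of step $j$, go through the intervals $I$ with $\tau(I)=j$
and $|I|\ge2$, parents before children. Divide $H_I$ between the two
children of $I$ by Lemma \ref{l33}, applied with the current nonzero loads.
Then let $D_j$ be the union of the perfect matchings $H_{\{x\}}$ with
$x\in J_j$.

\begin{claim}
\label{c36}
The subgraph $D_j$ is $(s,O(k/\ell^2))$-sparse, and at the beginning of step
$j$ every load $\omega$ satisfies $\omega(D_j)=O(k/\ell^3)$.
\end{claim}
{\bf Proof:}\,
Fix a load, and let $x(I)$ be the weight it gives to $H_I$ at the beginning
of step $\tau(I)$. Let $I'$ be a child of $I$, at depth $i$. Then $|I'|$
differs from $K2^{-i}$ by less than $1$, and
$\tau(I')-\tau(I)\le|I'|/k+1$. Lemma \ref{l33} and the bound on the growth
of a load give
$$
x(I')\le\Big(\frac12+\frac1\ell\Big)x(I)+\frac{NK2^{-i}}k+O(N).
$$
Since $(\frac12+\frac1\ell)^i\le e^42^{-i}$ for $i\le2\ell$, iterating this
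from the root shows that every interval $I$ satisfies
$$
x(I)=O\Big(|I|\Big(\frac1N+\frac{\ell N}k\Big)+N\Big)
=O\big(|I|/\ell^3+\ell^5\big).
$$
In the same way, Claim \ref{c34}(iii) and Lemma \ref{l33} show that $H_I$ is
$(s,O(|I|/\ell^2+\ell^3))$-sparse. Now $J_j$ is a disjoint union of
intervals of the tree, at most two of each depth, and all of these have
$\tau=j$. Summing over them and using $k\ge\ell^9$ proves the claim. \qed

\medskip
Suppose that (A), (B) and (C) hold after step $j-1$, and put $a=p(j)$. At
each clone $u$ we must match the $k$ copies with $X(a)=u$ to the $k$ arcs of
$D_j$ leaving $u$. Call a pair consisting of such a copy $X$ and such an arc
$uv$ {\em forbidden} if $\pi(v)\in B_a(X)$. Put
$f=\lfloor3\ell\theta k\rfloor$ and $r=k-2f$.

\begin{claim}
\label{c37}
At each clone there are $r$ pairwise disjoint perfect matchings between the
copies and the arcs that use no forbidden pair.
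\end{claim}
{\bf Proof:}\,
Since $s2^{-3\ell}<1$, property (C) gives
\begin{equation}
\label{e33}
g_a(u,w)\le3\ell\theta k\quad\mbox{for all }u\mbox{ and }w.
\end{equation}
So each arc is in at most $f$ forbidden pairs. The arcs forbidden to a given
copy are covered by one load of type (L1) and, by (\ref{e32}) and Claim
\ref{c35}, at most $\ell$ loads of type (L2). By Claim \ref{c36} their
number is $O(k/\ell^2)$, which is also at most $f$.

By Ore's theorem, a bipartite graph with two classes of size $k$ has an
$r$-regular spanning subgraph if, for all $x$ and $y$, any $x$ vertices of
one class and $y$ vertices of the other span at least $r(x+y-k)$ edges. In
the graph of the pairs that are not forbidden, assuming by symmetry that
$x\le y$, they span at least $xy-fx$ edges, and
$$
xy-fx-r(x+y-k)=(k-x-2f)(k-y)+fx .
$$
This is clearly nonnegative if $k-x\ge2f$. Otherwise $k-y<2f$, and it is at
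least $-4f^2+f(k-2f)\ge0$. The $r$-regular subgraph splits into $r$ perfect
matchings. \qed

\medskip
At each clone choose one of these $r$ matchings, uniformly and
independently, and put $X(j)=v$ when $X$ is matched to $uv$. Any outcome
satisfies (A) and (B).

\begin{claim}
\label{c38}
With positive probability (C) holds for $i=j$.
\end{claim}
{\bf Proof:}\,
The sets $B_j(X)$ do not depend on the choices just made. For a clone $v$
and a vertex $w\ne\pi(v)$, the number $g_j(v,w)$ is a sum of $k$ independent
indicators, one for each in-neighbor of $v$ in $D_j$. By Hoeffding's
inequality it exceeds its expectation by more than $\theta k/2$ with
probability at most $e^{-\theta^2k/2}\le Q^{-4}$. For a given $v$, at most
$k^2(m+\ell K)$ of these sums are not identically zero, and each choice
affects $k$ clones $v$. By Lemma \ref{l31} we can therefore arrange that
\begin{equation}
\label{e34}
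g_j(v,w)\le{\rm E}\,g_j(v,w)+\theta k/2\quad\mbox{for all }v\mbox{ and }w.
\end{equation}
We show that this implies (C).

Fix $w$. At most $mNk$ copies have $\pi(X(i))=w$ for some $i<j$. There are
$NK$ clones $u$ with $w\in\Gamma(u)$, so for each $i\in P(j)$ there are
$NKk$ copies with $w\in\Gamma(X(i))$. Hence
$\sum_vg_j(v,w)\le2\ell NKk$, and $|U_1(j,w)|\le2\ell NK/\theta=s/2$.

Now let $1\le t<3\ell$. Put $A=U_t(a,w)$, and let $A'$ be the set of clones
with at least $k/(30\ell)$ in-neighbors in $A$ in the digraph $D_j$. Then
$|A'|\le|A|/2$. Otherwise $A$ is nonempty, and together with
$\lceil|A|/2\rceil$ members of $A'$ it gives a set of at most $2|A|\le s$
vertices of $H$ spanning at least $k|A|/(60\ell)$ edges of $D_j$, contrary
to Claim \ref{c36}. Since $|A|\le s2^{-t}$, it suffices to show that
$U_{t+1}(j,w)\subseteq A'$.

Let $v\notin A'$. We may assume that $\pi(v)\ne w$. By (\ref{e32}),
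$$
B_j(X)\subseteq B_a(X)\cup\Gamma(X(a))\cup\{\pi(X(i)):a\le i<j\}.
$$
Let $\omega_3$ and $\omega_4$ be the loads at $v^-$ of type (L3) for $w$ and
of type (L4) for $(a,w)$, at the beginning of step $j$. A given copy is
matched to a given arc with probability at most $1/r$. Therefore
$$
{\rm E}\,g_j(v,w)\le\frac1r\Big(\sum_{u:\,uv\in D_j}g_a(u,w)
+k\,\omega_3(D_j)+k\,\omega_4(D_j)\Big).
$$
Here the copies with $\pi(X(a))=w$, which $g_a$ ignores, are counted by
$\omega_4$. As $v\notin A'$, inequality (\ref{e33}) shows that the sum over
$u$ is at most
$$
k\cdot t\theta k+\frac k{30\ell}\cdot3\ell\theta k=(t+0.1)\theta k^2 .
$$
By Claim \ref{c36} the other two terms are $O(k^2/\ell^3)$, and so together
they are at most $0.1\,\theta k^2$. Finally, $k/r\le1+0.007/\ell$ and
$t<3\ell$. Thus ${\rm E}\,g_j(v,w)\le(t+\frac12)\theta k$, and (\ref{e34})
gives $v\notin U_{t+1}(j,w)$. \qed

\medskip
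This completes step $j$, and with it the proof of the theorem. \qed

\section{Concluding remarks and open problems}

For a tree with $m$ edges, we have shown that all regular graphs whose
degree is a multiple of $2m$ can be decomposed once the degree reaches
$O(m\log^{14}m)$. The conjecture of Graham and H\"aggkvist is that degree
$2m$ is already enough, and we do not prove this. A natural next goal is a
linear bound. Our argument loses logarithmic factors in the number of
halvings, the number of reservations held by a copy, the number of levels in
(C), and the applications of the Local Lemma, so a linear bound seems to
need a new idea.

The decomposition that we construct is balanced: each vertex of the graph
plays the role of each vertex of $T$ in exactly $d/(2m)$ copies. If $d$ is
even and at least $2Cm\log^{14}(m+1)+2m$, but is not divisible by $2m$, we
can first remove fewer than $m$ two-factors. Thus the copies of $T$ can
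cover all the edges outside a regular subgraph of degree less than $2m$.

Regularity provides the divisibility that the halving needs. It also bounds
the number of copies passing through a vertex, which is used for the loads
(L4) and for the first level in (C). Both of these bounds fail at vertices
of very high degree. Is it nevertheless true that edge-connectivity
$m\log^{O(1)}m$ forces a $T$-decomposition of every graph whose size is
divisible by $m$?

It would also be interesting to meet the two demands of the introduction
together. Under what conditions can the edges of a regular graph be
partitioned into spanning forests in which every component is a copy of a
given tree? Some condition besides divisibility is needed, since for a
single edge this asks for a $1$-factorization.

\begin{thebibliography}{99}

\bibitem{AMR}
N. Alon, C. McDiarmid and B. Reed, Star arboricity,
Combinatorica 12 (1992), 375--380.

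\bibitem{AS}
N. Alon and J. H. Spencer, The Probabilistic Method, fourth edition,
Wiley, 2016.

\bibitem{AW}
N. Alon and N. Wormald, High degree graphs contain large-star factors, in:
Fete of Combinatorics and Computer Science, Bolyai Soc. Math. Stud. 20
(2010), 9--21; arXiv:0810.2053.

\bibitem{BF}
J. Beck and T. Fiala, ``Integer-making'' theorems,
Discrete Appl. Math. 3 (1981), 1--8.

\bibitem{BHLMT}
J. Bensmail, A. Harutyunyan, T.-N. Le, M. Merker and S. Thomass\'e,
A proof of the Bar\'at--Thomassen conjecture,
J. Combin. Theory Ser. B 124 (2017), 39--55.

\bibitem{BL}
Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap,
Combinatorica 26 (2006), 495--519.

\bibitem{CGPSSW}
T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani and J. Wang, Graph
sparsification, spectral sketches, and faster resistance computation, via
short cycle decompositions, Proc. 59th IEEE FOCS, 2018.

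\bibitem{Ha}
R. H\"aggkvist, Decompositions of complete bipartite graphs, in: Surveys in
Combinatorics 1989, London Math. Soc. Lecture Note Ser. 141, 115--147.

\bibitem{Has}
M. Hasanvand, Edge-decompositions of $O(m)$-edge-connected graphs into
isomorphic copies of a fixed tree of size $m$, arXiv preprint, 2022.

\bibitem{KS}
P. Keevash and K. Staden, Ringel's tree packing conjecture in quasirandom
graphs, J. Eur. Math. Soc. 27 (2025).

\bibitem{LRR}
A. Levy, H. Ramadas and T. Rothvoss, Deterministic discrepancy minimization
via the multiplicative weight update method, Proc. IPCO, 2017.

\bibitem{MMPS}
R. Montgomery, A. M\"uyesser, A. Pokrovskiy and B. Sudakov, Approximate path
decompositions of regular graphs, arXiv preprint, 2024.

\bibitem{MPS}
R. Montgomery, A. Pokrovskiy and B. Sudakov, A proof of Ringel's conjecture,
Geom. Funct. Anal. 31 (2021), 663--720.

\bibitem{Ne}
R. Nenadov, Star-factors in graphs of high degree, arXiv:1611.04712.

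\bibitem{ST}
D. D. Sleator and R. E. Tarjan, A data structure for dynamic trees,
J. Comput. System Sci. 26 (1983), 362--391.

\end{thebibliography}
\end{document}
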